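\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\Z{\mathbb{Z}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\e{\epsilon}
\def\d{\delta}
\newcommand{\Vaisala}{V\"ais\"al\"a}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Quasiconformal Extension with One Extra Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge3$, a quasisymmetric embedding of a closed $n$-ball into $\R^n$ may have no homeomorphic extension to $\R^n$. We prove that it always extends to a quasiconformal homeomorphism of $\R^{n+1}$, and that the same holds in the bi-Lipschitz category. Consequently, a quasiconformal map of $\B^n$ onto a bounded domain extends to $\R^{n+1}$ if and only if that domain is uniform. We also obtain a version of Gehring's theorem on slit domains in all dimensions. The proof rests on an extension criterion that is valid in every dimension, including four.
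\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Every quasisymmetric embedding of a closed disk into the plane extends to a quasiconformal homeomorphism of $\R^2$. Equivalently, a quasiconformal map of the disk onto a bounded domain extends exactly when the domain is uniform (\cite{Ah}, \cite{MS}). In higher dimensions this fails for topological reasons: Gehring \cite{Ge2} realized the wild Fox--Artin ball as a bi-Lipschitz image of the round ball. The classical extension theorems therefore assume more. They require the map to be defined on a collar of the ball (\cite{Ge2}, \cite{GaV}), or the exterior of its image to be quasiconformally standard (\cite{Ge1}, \cite{Va2}), or the map to be locally close to a similarity \cite{TV3}.

One may instead allow the extension to live in a larger space. Quasiconformal homeomorphisms of the whole of $\R^n$ extend to $\R^{n+1}$ by the theorem of Tukia and \Vaisala{} \cite{TV2}, which completed work of Beurling, Ahlfors and Carleson. For a map defined only on a set $A\subset\R^n$ the problem is the following.

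\smallskip
\emph{When does a quasisymmetric embedding $f\colon A\to\R^n$ extend to $\R^N$ for some $N>n$, and how large must $N$ be?}
\smallskip

Trotsenko and \Vaisala{} \cite{TrV} showed that some connectivity of $A$ is needed. Vellis \cite{Ve} characterized the subsets of a line for which all such maps extend to quasisymmetric embeddings of the line, in a dimension that depends on the distortion. For bi-Lipschitz maps an extension always exists in high enough dimension \cite{DS}, and $N=2n$ suffices by Alestalo and \Vaisala{} \cite{AV}. We know of no earlier result that extends an arbitrary quasisymmetric embedding of a ball of dimension $n\ge3$, whatever the value of $N$.

In this article we solve the problem for balls and half-spaces, with the best possible $N$.

\begin{thm}\label{thm:main}
Let $n\ge3$ and let $A$ be a closed ball or a closed half-space in $\R^n$. Then every $\eta$-quasisymmetric embedding $f\colon A\to\R^n$ extends to a $K$-quasiconformal homeomorphism of $\R^{n+1}$, where $K$ depends only on $n$ and $\eta$.
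\end{thm}

The same construction lowers the dimension $2n$ of \cite{AV} to $n+1$ for these sets.

\begin{thm}\label{thm:lip}
With $n$ and $A$ as above, every $L$-bi-Lipschitz embedding $f\colon A\to\R^n$ extends to an $L'$-bi-Lipschitz homeomorphism of $\R^{n+1}$, where $L'$ depends only on $n$ and $L$.
\end{thm}

The image $f(A)$ may be wild in $\R^n$, so the extra dimension cannot be dropped for any $n\ge 3$; see Remark \ref{rem:sharp}. The constants come from a compactness argument and are not explicit.

Gehring \cite{Ge3} proved that a planar Jordan domain $\Omega$ is a quasidisk exactly when the slit domain $\R^3\setminus\overline\Omega$ is a quasiconformal image of the exterior of a ball. Theorem \ref{thm:main} carries this result, and the planar extension theorem, to all dimensions.

\begin{cor}\label{cor:slit}
Let $n\ge3$ and let $f$ be a quasiconformal map of $\B^n$ onto a bounded domain $\Omega\subset\R^n$. The following are equivalent.
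\begin{enumerate}
\item $\Omega$ is uniform.
\item $f$ extends to a quasiconformal homeomorphism of $\R^{n+1}$.
\end{enumerate}
If $\partial\Omega$ is a topological $(n-1)$-sphere, they are also equivalent to
\begin{enumerate}
\item[(3)] $\R^{n+1}\setminus\overline\Omega$ is quasiconformally equivalent to $\R^{n+1}\setminus\overline{\B^{n+1}}$.
\end{enumerate}
\end{cor}

In contrast to the planar case, (3) does not force $\Omega$ to be the image of a ball under a homeomorphism of $\R^n$.

The most delicate case is $n=3$, since the extension then takes place in $\R^4$. The usual way to turn a topological construction into a quasiconformal one is Sullivan's approximation theory (\cite{Su}, \cite{TV1}), which fails in dimension four \cite{DoS}. We use a criterion, Theorem \ref{thm:criterion}, whose proof needs no approximation theory. It says that a quasisymmetric embedding of a half-space extends if the image of each of its blow-ups can be pushed into its own interior by small quasiconformal maps. No bound on the dilatations of these maps is assumed, so qualitative theorems from topology suffice to verify the hypothesis. The topological ancestors of this step are the unknotting theorem of Gillman \cite{Gi} and the theory of inflations of cells; see \cite{DV}.

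In Section \ref{sec:cones} we extend $f$ to a wedge in $\R^{n+1}$, using the double cones of Vellis and Wu \cite{VW}. Section \ref{sec:cells} contains the topology of cells in a hyperplane. The extension criterion is proved in Section \ref{sec:criterion}, and the results stated above are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}
We identify $\R^n$ with $\R^n\times\{0\}\subset\R^{n+1}$, and write $e_1,\dots,e_N$ for the standard basis of $\R^N$. A homeomorphism of $\R^N$ is \emph{$\e$-small} if it moves each point by at most $\e$. Its \emph{support} is the closure of the set of points that it moves. The notation $a\simeq b$ means that $a/b$ lies between two positive constants depending only on the dimension and on $\eta$.

An embedding $f$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $|p-q|\le t|p-q'|$ implies $|f(p)-f(q)|\le\eta(t)|f(p)-f(q')|$. Quasiconformal maps are allowed to reverse orientation. We use the following standard facts, all of which are quantitative; see \cite{He}, \cite{Va1}. A quasisymmetric embedding of a domain of $\R^N$ into $\R^N$ is quasiconformal. A quasiconformal embedding of $B(p,2r)$ into $\R^N$ is quasisymmetric on $B(p,r)$, and a quasiconformal embedding of $\R^N$ into itself is onto. Hyperplanes and points are removable for quasiconformality. A quasisymmetric embedding of a closed subset of $\R^N$ is proper. The $\eta$-quasisymmetric embeddings of such a set that are normalized at two points form a compact family under locally uniform convergence.

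A domain $D$ is \emph{$c$-uniform} if any $p_1,p_2\in D$ are joined by a curve of length at most $c|p_1-p_2|$, each of whose points $q$ cuts off a subarc of length at most $c\dist(q,\partial D)$. A set $X$ is \emph{linearly locally connected} (LLC) if, for some $c$ and all $p$ and $r$, any two points of $X\cap B(p,r)$ lie on a continuum in $X\cap B(p,cr)$, and any two points of $X\setminus B(p,r)$ lie on a continuum in $X\setminus B(p,r/c)$.

\begin{thm}[{\cite{GM}, \cite[Section 5]{Va2}}]\label{thm:uniform}
Let $u\colon D\to D'$ be quasiconformal and let $D$ be uniform. The following are quantitatively equivalent: $D'$ is uniform; $D'$ is LLC; $u$ is quasim\"obius.
\end{thm}

Quasisymmetric maps are quasim\"obius, and quasim\"obius maps extend to the closures in $\R^N\cup\{\infty\}$. A quasim\"obius map between bounded sets is quasisymmetric. So is, quantitatively, one whose extension fixes $\infty$ \cite{Va2}.

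Let $k_D$ denote the quasihyperbolic metric of a domain $D\subsetneq\R^m$. Recall that
\begin{equation}\label{eq:qh}
|p-q|\le(\exp k_D(p,q)-1)\dist(p,\partial D).
\end{equation}
A homeomorphism $u\colon D\to D'$ is \emph{solid} if $u$ and $u^{-1}$ are uniformly continuous in the quasihyperbolic metrics. Quasiconformal maps are solid, quantitatively.

\begin{thm}[{\cite[Theorem 7.12]{TV1}}]\label{thm:approx}
Let $m\ne4$, let $u\colon D\to D'$ be a solid homeomorphism between proper subdomains of $\R^m$, and let $\e>0$. Then there is a homeomorphism $u^*\colon D\to D'$ with $k_{D'}(u,u^*)\le\e$ that is $L$-bi-Lipschitz in the quasihyperbolic metrics. Here $L$ depends only on $m$, $\e$ and the two moduli of continuity.
\end{thm}

\begin{thm}[\cite{TV2}]\label{thm:TV}
A $K$-quasiconformal homeomorphism of $\R^n$ extends to a $K'$-quasiconformal homeomorphism of $\R^{n+1}$, with $K'=K'(n,K)$.
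\end{thm}

We also need a well-known pasting lemma.

\begin{lem}\label{lem:paste}
Let $u$ be a sense-preserving homeomorphism of $\R^N$ that is the identity outside an open set $U$. If $u$ is $K$-quasiconformal (resp. locally $L$-bi-Lipschitz) in $U$, then it is $K$-quasiconformal (resp. $L$-bi-Lipschitz) in $\R^N$.
\end{lem}

\begin{proof}
The map $u-\id$ is continuous and vanishes off $U$, and $|Du|^N\le KJ_u$ is integrable over bounded subsets of $U$. Truncating the coordinate functions near $0$ shows that $u-\id\in W^{1,N}_{\rm loc}(\R^N)$, with derivative zero almost everywhere off $U$. This gives the first claim. For the second, apply the same argument to $u$ and $u^{-1}$.
\end{proof}

\section{Double cones over quasisymmetric half-spaces}\label{sec:cones}
In this section we thicken the given embedding. Put
\[ H=\{y\in\R^n\colon y_1\ge0\},\qquad Q=\{x\in\R^{n+1}\colon x_1\ge-|x_{n+1}|\}. \]
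In the polar coordinates $(x_1,x_{n+1})=(\varrho\cos\vartheta,\varrho\sin\vartheta)$, the set $H$ is $\{\vartheta=0\}$ and $Q$ is the wedge $\{|\vartheta|\le3\pi/4\}$. Both contain the edge $\{\varrho=0\}$.

\begin{prop}\label{prop:wedge}
Let $n\ge3$ and let $f\colon H\to\R^n$ be $\eta$-quasisymmetric. Then there are an $\eta_1$-quasisymmetric embedding $\Phi\colon Q\to\R^{n+1}$ and a $K_1$-quasiconformal homeomorphism $u$ of $\R^n$ such that $u(H)=H$ and $\Phi\circ u=f$ on $H$. Here $\eta_1$ and $K_1$ depend only on $n$ and $\eta$. If $f$ is $L$-bi-Lipschitz, we may take $u=\id$ and $\Phi$ bi-Lipschitz with a constant depending only on $L$.
\end{prop}

For a domain $\Omega\subsetneq\R^n$ write $d(w)=\dist(w,\R^n\setminus\Omega)$. The \emph{double cone} over $\Omega$ is
\[ \K(\Omega)=\{(w,z)\in\R^n\times\R\colon |z|<d(w)\}. \]
A homeomorphism $h\colon\Omega_0\to\Omega$ lifts to a homeomorphism $\K(\Omega_0)\to\K(\Omega)$ by
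\begin{equation}\label{eq:lift}
(y,z)\mapsto(h(y),\lambda(y)z),\qquad \lambda(y)=\frac{\dist(h(y),\partial\Omega)}{\dist(y,\partial\Omega_0)}.
\end{equation}
This lift, and the fact that it is quasiconformal when $h$ satisfies Koebe-type estimates, are taken from \cite[Section 4]{VW}.

\begin{lem}\label{lem:coneuniform}
If $\Omega$ is $c$-uniform, then $\K(\Omega)$ is $c'$-uniform with $c'=c'(c)$.
\end{lem}

\begin{proof}
The function $\Delta(w,z)=d(w)-|z|$ is $\sqrt2$-Lipschitz and is positive exactly on $\K(\Omega)$. Hence the distance to $\partial\K(\Omega)$ is at least $\Delta/\sqrt2$. Let $p_i=(w_i,z_i)\in\K(\Omega)$ and $R=|p_1-p_2|$.

If $|z_1|,|z_2|\le3R$, join each $p_i$ vertically to $(w_i,0)$, and join $w_1$ to $w_2$ by a uniform curve in $\Omega$. On the vertical segments $\Delta$ grows at unit speed. If a point $w$ of the curve is at arclength $l$ from the nearer end $w_i$, then $l\le c\,d(w)$ and $|z_i|\le d(w)+l$, so $|z_i|+l\le(1+2c)d(w)$.

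Otherwise we may assume $z_1>3R$, so that $z_2>2R$. Move both points down by $2R$ and join the resulting points by a segment. On this segment $\Delta\ge(2-\sqrt2)R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wedge}]
Let $W=\K(\Int H)=\{(y,z)\colon|z|<y_1\}$. The map $\vartheta\mapsto\vartheta/3$ takes $Q$ onto $\overline W$, is bi-Lipschitz, and fixes $H$ pointwise. It is therefore enough to define $\Phi$ on $\overline W$. For bi-Lipschitz $f$ we take $\Phi(y,z)=(f(y),z)$.

In general, let $\Omega=f(\Int H)$. By Theorem \ref{thm:uniform} and Lemma \ref{lem:coneuniform}, the domains $\Omega$, $W$ and $\K(\Omega)$ are uniform. We shall find $u$ and a quasiconformal map $\Phi\colon W\to\K(\Omega)$ with $\Phi\circ u=f$ on $\Int H$, with dilatations depending only on $n$ and $\eta$. Then $\Phi$ is quasim\"obius by Theorem \ref{thm:uniform}. Its extension to the closure fixes $\infty$ because $f$ is proper, so $\Phi$ is quasisymmetric on $\overline W$.

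\emph{Case 1.} Suppose that $n=3$. Theorem \ref{thm:approx} gives a homeomorphism $h\colon\Int H\to\Omega$ with $k_\Omega(f,h)\le1$ that is $L$-bi-Lipschitz in the quasihyperbolic metrics. Let $\Phi$ be its lift \eqref{eq:lift}. Almost everywhere, the singular values of $Dh$ lie in $[\lambda/L,L\lambda]$, and $|\nabla\lambda|\le(L+1)\lambda/y_1$. Since $|z|<y_1$ in $W$, the block triangular matrix $D\Phi/\lambda$ and its inverse are bounded. Thus $\Phi$ is quasiconformal. The quasiconformal map $u=h^{-1}\circ f$ of $\Int H$ moves points a quasihyperbolic distance at most $L$. By \eqref{eq:qh} it extends by the identity to $\R^3$.

\emph{Case 2.} Suppose that $n\ge4$. We take $u=\id$ and approximate in dimension $n+1$, adapting the solid extension of \cite{TV2}. For $0\le r\le y_1$ let
\[ \mu(y,r)=\max_{|y'-y|\le r}|f(y')-f(y)|. \]
This function is continuous, and it is strictly increasing in $r$ because $f$ is open on $\Int H$. Let $D$ and $D'$ be the parts of $W$ and $\K(\Omega)$ where $z>0$. Define a homeomorphism $\Phi_0\colon D\to D'$ by
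\[ \Phi_0(y,z)=\bigl(f(y),\nu(y,z)\mu(y,z)\bigr),\qquad \nu(y,z)=\frac{d(f(y))}{\mu(y,z)+\mu(y,y_1-z)}\simeq1. \]

We claim that $\Phi_0$ is solid, with moduli depending only on $n$ and $\eta$. The map $\Phi_0$ intertwines the bi-Lipschitz involutions $(y,z)\mapsto(y,y_1-z)$ of $D$ and $(w,z)\mapsto(w,d(w)-z)$ of $D'$. So it suffices to consider points $p=(y,z)$ with $z\le y_1/2$. For these, $\dist(p,\partial D)\simeq z$ and $\dist(\Phi_0(p),\partial D')\simeq\mu(y,z)$. Consider the maps
\begin{equation}\label{eq:rescaled}
q\mapsto\frac{\Phi_0(p+zq)-\Phi_0(p)}{\mu(y,z)},\qquad |q|\le1/2,
\end{equation}
for all such $f$ and $p$. Given a sequence of them, pass to a subsequence along which $y_1/z$ has a limit in $[2,\infty]$, the numbers $\nu(p)$ converge, and the maps $y'\mapsto(f(y+zy')-f(y))/\mu(y,z)$ converge to a quasisymmetric embedding $f_\infty$. If $y_1/z$ stays bounded, the maps \eqref{eq:rescaled} converge uniformly to a translate of the map $\Phi_0$ built from $f_\infty$. If $y_1/z\to\infty$, quasisymmetry gives $\nu(p+zq)/\nu(p)\to1$ uniformly. The limit is then
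\[ (y',z')\mapsto\bigl(f_\infty(y'),\,c\,(\mu_\infty(y',1+z')-1)\bigr), \]
where $c>0$ and $\mu_\infty$ is built from $f_\infty$. In both cases the limit is an embedding. Hence the maps \eqref{eq:rescaled} are equicontinuous, their images contain a fixed ball about $0$, and their inverses are equicontinuous there. The claim follows.

Theorem \ref{thm:approx} now gives a quasiconformal map $\Phi\colon D\to D'$ with $k_{D'}(\Phi,\Phi_0)\le1$. By \eqref{eq:qh}, its boundary values on $\Int H$ are those of $\Phi_0$, namely $f$. Reflection in $\R^n$ extends $\Phi$ to $W$.
\end{proof}

\section{Cells in a hyperplane}\label{sec:cells}
A wild cell cannot in general be pushed into its interior by small homeomorphisms of $\R^n$. We show that in $\R^{n+1}$ it can be pushed arbitrarily close to its interior. The statement is purely qualitative.

\begin{prop}\label{prop:push}
Let $n\ge3$, let $E\subset\R^n$ be homeomorphic to $\overline{\B^n}$, and let $\Omega$ be its interior in $\R^n$. For every open set $O\subset\R^{n+1}$ containing $\Omega$ and every $\e>0$, there is an $\e$-small bi-Lipschitz homeomorphism $\psi$ of $\R^{n+1}$ with $\psi(E)\subset O$.
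\end{prop}

It suffices to treat $O=\Omega\times\R$. Indeed, in that case $\psi(E)\subset Y\times[-\e,\e]$ for a compact set $Y\subset\Omega$. An $\e$-small piecewise linear change of the last coordinate then carries this set into any given neighborhood of $Y$.

\subsection{Cells of dimension at least four}
We use the theorem of \v Cernavski\u\i{} \cite{Ce} and Daverman \cite{Da}; see also \cite[Section 7.6]{DV}. \emph{Let $S\subset\R^{n+1}$ be a topological $n$-sphere, $n\ge4$. Suppose that for every neighborhood $U$ of a point $p\in S$, all loops in $\R^{n+1}\setminus S$ sufficiently close to $p$ contract in $U\setminus S$. Then $S$ is bicollared.}

The lift \eqref{eq:lift} of a homeomorphism $\overline{\B^n}\to E$ extends to the closures. So $\overline{\K(\Omega)}$ is an $(n+1)$-cell containing $E$, and $S=\partial\K(\Omega)$ is an $n$-sphere that satisfies the hypothesis for loops in $\K(\Omega)$. Away from $\partial\Omega$, the sphere $S$ is locally a Lipschitz graph. It remains to consider exterior loops near a point $w_0\in\partial\Omega$. The map
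\begin{equation}\label{eq:shift}
(w,z)\mapsto(w,z-\operatorname{sgn}(z)d(w))
\end{equation}
takes the exterior of $S$ homeomorphically onto $\R^{n+1}\setminus E$, and it changes distances to $w_0$ by a factor of at most $2$. So let $\gamma$ be a polygonal loop in $\R^{n+1}\setminus E$ close to $w_0$. The hyperplane $\R^n$ cuts it into finitely many arcs. A complementary domain of an $(n-1)$-sphere in $\R^n$ is uniformly locally connected \cite[Chapter II]{Wi}. Hence the endpoints of the arcs can be joined to a common point by paths in $\R^n\setminus E$ close to $w_0$. This writes $\gamma$ as a product of loops, each of which misses $E$ and lies in a small closed upper or lower half-ball about $w_0$. Each of them contracts linearly to a point of the open half-ball.

Thus $S$ is bicollared. Pushing along the collar gives an $\e/2$-small homeomorphism $\psi_0$ with compact support and with $\psi_0(E)\subset\K(\Omega)\subset\Omega\times\R$. Apply Theorem \ref{thm:approx} to $\psi_0$ in an open ball $D$ containing its support. The approximation $\psi$ satisfies $\dist(\psi(p),\partial D)\le C\dist(p,\partial D)\le C^2\dist(\psi(p),\partial D)$ for some $C$. So it is locally bi-Lipschitz in the Euclidean metric, with a uniform constant. By \eqref{eq:qh} and Lemma \ref{lem:paste} it extends by the identity to a bi-Lipschitz homeomorphism of $\R^{n+1}$. A sufficiently close approximation has the required properties.

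\subsection{Cells of dimension three}
Here the map must be built by hand. We use two theorems on a topological $2$-sphere $\Sigma\subset\R^3$. Fix a homeomorphism $\iota$ from the boundary of a tetrahedron onto $\Sigma$.

\begin{thm}[{McMillan \cite{Mc}; see also \cite[Section 5.3]{BC}}]\label{thm:McMillan}
For every $\d>0$, the sphere $\Sigma$ has a neighborhood $M\cup T_1\cup\dots\cup T_m$ with the following properties. The polyhedron $M$ is homeomorphic to $\Sigma\times[0,1]$, and each of its boundary components is the image of an embedding within $\d$ of $\iota$. The $T_i$ are disjoint polyhedral handlebodies of diameter less than $\d$, and $T_i\cap M$ is a disk in $\partial T_i\cap\partial M$.
\end{thm}

\begin{thm}[Craggs \cite{Cr}]\label{thm:Craggs}
For every $\e>0$ there is $\d>0$ such that any two piecewise linear embeddings within $\d$ of $\iota$ differ by an $\e$-small piecewise linear homeomorphism of $\R^3$ with compact support.
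\end{thm}

Let $\Sigma=\partial E$. Choose $\d<\e$ by Theorem \ref{thm:Craggs}, and then $M$ and the $T_i$ by Theorem \ref{thm:McMillan}.

\emph{Step 1.} Let $X_0$ be the polyhedral ball bounded by the outer component of $\partial M$, and discard the $T_i$ that lie in $X_0$. The handlebody $X=X_0\cup\bigcup T_i$ contains $\Sigma$ and has connected complement. Hence $E\subset X$.

Since $E$ is a cell, $\iota$ can be approximated by embeddings into $\Omega$. By Bing's approximation theorem \cite{Bi1} these may be taken piecewise linear, and so may the parametrization of $\partial X_0$. Theorem \ref{thm:Craggs} gives an $\e$-small homeomorphism $h$ with $h(\partial X_0)\subset\Omega$. As $\R^3\setminus\Omega$ is connected and unbounded, $X_0$ lies in the open set $\Omega'=h^{-1}(\Omega)$.

Each $T_i$ collapses to the union of the disk $T_i\cap X_0$ and a finite graph $\Gamma_i$ that meets $X_0$ in a single point $b_i$. Put $Y=X_0\cup\bigcup\Gamma_i$.

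\emph{Step 2.} We construct a $4\d$-small bi-Lipschitz homeomorphism $\psi_1$ of $\R^4$ with $\psi_1(Y)\subset\Omega'\times\R$. The idea is to lift the graphs to different heights and to shrink each one in its own level.

Choose an open ball $D_i\subset\Omega'$ with center $b_i$ and radius less than $\d$. The lines that join a point $b_j$, $j\ne i$, to a point of $\Gamma_i$ cover a set of measure zero. Pick $a_i\in D_i$ outside this set, and let $J_i$ be the union of the segments from $a_i$ to $\Gamma_i$. Then $\diam J_i<2\d$, and $b_j\notin J_i$ for $j\neq i$. Choose $\rho>0$ such that each ball $\overline B(b_j,\rho)$ lies in $D_j$ and misses $J_i$ for all $i\ne j$.

Fix distinct heights $z_i\in(0,\d)$, and choose smooth functions as follows.
\begin{itemize}
\item $\beta\colon\R^3\to[0,\d]$ has compact support, vanishes on $X_0$, and equals $z_i$ on $\Gamma_i\setminus B(b_i,\rho)$.
\item $\chi_i\colon\R^3\to[0,1]$ equals $1$ on $J_i$, vanishes on $B(b_j,\rho)$ for $j\neq i$, and has support of diameter less than $3\d$.
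\item $\zeta_i\colon\R\to[0,1]$ satisfies $\zeta_i(z_i)=1$, and the $\zeta_i$ have disjoint supports in $(0,\d)$.
\end{itemize}
Let $\psi_1$ be the shear $(y,z)\mapsto(y,z+\beta(y))$ followed by the time-$t$ map of the vector field
\[ \sum_i\zeta_i(z)\chi_i(y)\,(a_i-y,\,0). \]
The flow preserves $z$, and at most one summand is active on each level. Hence $\psi_1$ is $4\d$-small for every $t$. It fixes $X_0$. A point of $\Gamma_j\cap B(b_j,\rho)$ is, after the shear, either fixed by the flow or moved toward $a_j$, so it stays in $D_j\times\R$. The set $\Gamma_i\setminus B(b_i,\rho)$ is lifted to height $z_i$, where it flows inside $J_i$ and converges uniformly to $(a_i,z_i)$. So $\psi_1(Y)\subset\Omega'\times\R$ for large $t$.

\emph{Step 3.} The set $V=\{y\in\R^3\colon\psi_1(y,0)\in\Omega'\times\R\}$ is an open neighborhood of $Y$. The polyhedron $X$ collapses to $Y$ by collapses inside the $T_i$. So there is a piecewise linear homeomorphism $k$ of $\R^3$ with $k(X)\subset V$, supported in disjoint neighborhoods of the $T_i$ of diameter less than $\d$; see \cite[Chapter 3]{RS}. The map $\psi=(h\times\id)\circ\psi_1\circ(k\times\id)$ is bi-Lipschitz and $6\e$-small, and $\psi(E)\subset\Omega\times\R$. Since $\e$ was arbitrary, Proposition \ref{prop:push} is proved. \qed

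\section{Compressibility and quasiconformal extension}\label{sec:criterion}
In this section $N\ge2$ is arbitrary. Write $P_t=\{x\in\R^N\colon x_1\ge t\}$ and $P=P_0$. For an embedding $g\colon P\to\R^N$ and $p\in P$, $a\in\partial P$, $r>0$, set
\[ \ell_r(p)=|g(p+re_1)-g(p)|,\qquad g_{a,r}(p)=\frac{g(a+rp)-g(a)}{\ell_r(a)}. \]
We call $g$ \emph{normalized} if $g(0)=0$ and $|g(e_1)|=1$. We call $g$ \emph{compressible} if, for every compact $Z\subset P$ and every $\e>0$, there is an $\e$-small quasiconformal homeomorphism $\psi$ of $\R^N$ with
\[ \psi(g(Z))\subset g(\Int P). \]
If $\psi$ can always be chosen bi-Lipschitz, we call $g$ \emph{Lipschitz compressible}. No bound on the distortion of $\psi$ is required in either case.

\begin{thm}\label{thm:criterion}
Let $\G$ be a family of normalized $\eta$-quasisymmetric embeddings $P\to\R^N$ that is closed under locally uniform limits and under the rescalings $g\mapsto g_{a,r}$. If every member of $\G$ is compressible, then there is $K$ such that every member of $\G$ extends to a $K$-quasiconformal homeomorphism of $\R^N$.

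If $\eta$ is linear and every member of $\G$ is Lipschitz compressible, then the extensions may be taken $L$-bi-Lipschitz with a common $L$.
\end{thm}

Lemma \ref{lem:local} realizes one bounded piece of an inward push, approximately, by an ambient map. Lemma \ref{lem:global} assembles these pieces along the whole boundary at one scale. We then glue the scales together. Throughout, constants depend only on $\G$.

\subsection{A local push}
Let $C=[0,2]\times[-1,1]^{N-1}$. Fix a smooth function $\chi\colon\R^N\to[0,1]$ that is supported in $(-1,2)\times(-1,1)^{N-1}$ and equals $1$ on $[0,1]\times[-\frac12,\frac12]^{N-1}$. Let $\sigma$ be the time-one map of the field $\chi e_1$. It changes only the coordinate $x_1$, which it increases by at most $1$. It is the identity on $P\setminus C$, and
\begin{equation}\label{eq:sigma}
\sigma(C)\subset C,\qquad \sigma\bigl([0,\infty)\times[-\tfrac12,\tfrac12]^{N-1}\bigr)\subset P_1.
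\end{equation}

\begin{lem}\label{lem:local}
For every $\e\in(0,1]$ there is a finite set $\mathcal S(\e)$ of quasiconformal homeomorphisms of $\R^N$ such that, for each $g\in\G$, some $\phi\in\mathcal S(\e)$ satisfies:
\begin{enumerate}
\item[(i)] the support of $\phi$ lies in the open $\e$-neighborhood of $g(C)$;
\item[(ii)] $|\phi\circ g-g\circ\sigma|<\e$ on $P$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\in\G$ we have $|g(p)|\ge1/\eta(1/|p|)$ and $g(C)\subset\overline B(0,\eta(\diam C))$. So there is a compact set $Z$ with $C\subset Z\subset P$ such that $\dist(g(p),g(C))>1$ for all $g\in\G$ and $p\in P\setminus Z$. Given (i), both maps in (ii) equal $g$ on $P\setminus Z$. Hence, for a fixed $\phi$, conditions (i) and (ii) define an open subset of $\G$. Since $\G$ is compact, it suffices to find $\phi$ for a single $g$.

Let $\psi$ be an $\e'$-small quasiconformal homeomorphism with $\psi(g(Z))\subset g(\Int P)$, where $\e'<\e$ will be chosen below. By compactness, $\psi(g(Z))\subset g(P_c)$ for some $c>0$. Multiply the field $\chi e_1$ by a smooth function of $x_1$ that vanishes for $x_1\le c/2$ and equals $1$ for $x_1\ge c$. The time-one map $\hat\sigma$ of the new field agrees with $\sigma$ on $P_c$, and its support is a compact subset of $C\cap\Int P$. So $g\circ\hat\sigma\circ g^{-1}$ extends by the identity to a quasiconformal homeomorphism $S$ of $\R^N$. Put
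\[ \phi=\psi^{-1}\circ S\circ\psi. \]
Its support lies in $\psi^{-1}(g(C))$, which gives (i).

The map $T=g\circ\sigma\circ g^{-1}$ is continuous on the closed set $g(P)$ and is the identity off a compact set. So it is uniformly continuous. For $p\in Z$ we have $\phi(g(p))=\psi^{-1}(T(\psi(g(p))))$, and therefore
\[ |\phi(g(p))-g(\sigma(p))|\le\e'+|T(\psi(g(p)))-T(g(p))|. \]
This is less than $\e$ when $\e'$ is small enough.
\end{proof}

\subsection{Pushing at one scale}
For $g\in\G$ and $r,c>0$, consider the neighborhood
\[ U(r,c)=\bigcup_{p\in P}\overline B\bigl(g(p),c\,\ell_r(p)\bigr) \]
of $g(P)$. Put $c_0=\eta(\diam C)+1$.

\begin{lem}\label{lem:global}
There are constants $K_0$ and $\d>0$ such that, for every $g\in\G$ and $r>0$, some $K_0$-quasiconformal homeomorphism $\phi$ of $\R^N$ satisfies:
\begin{enumerate}
\item[(a)] $\phi$ is the identity on $g(P_{3r})$ and outside $U(r,c_0)$;
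\item[(b)] $\phi(U(r,\d))\subset g(\Int P_{r/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $g$ by $g_{0,r}$, we may assume $r=1$. Write $\ell=\ell_1$ and $B_p=\overline B(g(p),c_0\ell(p))$. Fix an integer $R>\diam C$ with $2c_0\eta(1/R)<1$. If $|p-q|\ge R$, then $\ell(p)$ and $\ell(q)$ are at most $\eta(1/R)|g(p)-g(q)|$. Hence
\begin{equation}\label{eq:disjoint}
B_p\cap B_q=\emptyset\quad\text{if }|p-q|\ge R.
\end{equation}
By quasisymmetry there is also a constant $c_1\ge1$ such that
\begin{equation}\label{eq:comparable}
\ell(p)\le c_1\ell(q)\quad\text{if }|p-q|\le R+1.
\end{equation}
Split the lattice $\{0\}\times\Z^{N-1}$ into its residue classes $\Lambda_1,\dots,\Lambda_m$ modulo $2R$. For a lattice point $a$ let $\sigma_a(p)=a+\sigma(p-a)$. The maps $\sigma_a$, $a\in\Lambda_j$, have disjoint supports; let $\sigma^j$ be their product. By \eqref{eq:sigma},
\begin{equation}\label{eq:total}
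\sigma^m\circ\dots\circ\sigma^1(P)\subset P_1.
\end{equation}
Say that $y\in\R^N$ is \emph{$\e$-close} to $p\in P$ if $|y-g(p)|\le\e\,\ell(p)$.

\smallskip
\emph{Claim.} For each $\e\in(0,1]$ there are $\d(\e)\in(0,\e]$ and $K(\e)$, independent of $g$, with the following property. For each $j$ there is a $K(\e)$-quasiconformal homeomorphism $\phi^j$ that satisfies (a) and is such that $\phi^j(y)$ is $\e$-close to $\sigma^j(p)$ whenever $y$ is $\d(\e)$-close to $p$.
\smallskip

To prove the claim, take $\e'>0$ with $2c_1\e'\le\e$ and $c_1\eta(1)\e'<1$. The finitely many maps in $\mathcal S(\e')$ are uniformly continuous. Choose $\d(\e)\le\e$ so that each of them takes points at distance at most $c_1\d(\e)$ to points at distance at most $\e'$.

For $a\in\Lambda_j$ take the member of $\mathcal S(\e')$ that corresponds to $g_{a,1}$, and conjugate it by the similarity $y\mapsto g(a)+\ell(a)y$. The resulting map $\phi_a$ is supported in the $\e'\ell(a)$-neighborhood of $g(a+C)$, hence in $B_a$, and
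\begin{equation}\label{eq:phia}
|\phi_a\circ g-g\circ\sigma_a|\le\e'\ell(a)\quad\text{on }P.
\end{equation}
If $p\in a+C$ and $q\in P_3$, then $|p-q|\ge1$, so
\[ |g(p)-g(q)|\ge\ell(p)/\eta(1)\ge\ell(a)/(c_1\eta(1))>\e'\ell(a). \]
Thus $\phi_a$ satisfies (a). The balls $B_a$, $a\in\Lambda_j$, are disjoint by \eqref{eq:disjoint}. They form a locally finite family, since $c_0\ell(a)\le|g(a)|/2$ for $|a|\ge R$ and $g$ is proper. Let $\phi^j$ be the product of these maps $\phi_a$. Its dilatation is at most the largest dilatation in $\mathcal S(\e')$.

Let $y$ be $\d(\e)$-close to $p$, so that $y\in B_p$. If no $a\in\Lambda_j$ has $|p-a|<R$, then $\phi^j(y)=y$ and $\sigma^j(p)=p$, and there is nothing to prove. Otherwise there is exactly one such $a$, and $\phi^j(y)=\phi_a(y)$, $\sigma^j(p)=\sigma_a(p)$. We have $|y-g(p)|\le c_1\d(\e)\ell(a)$ by \eqref{eq:comparable}. The choice of $\d(\e)$, \eqref{eq:phia} and \eqref{eq:comparable} now give
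\[ |\phi_a(y)-g(\sigma_a(p))|\le2\e'\ell(a)\le2c_1\e'\ell(\sigma_a(p))\le\e\,\ell(\sigma_a(p)). \]
This proves the claim.

We now choose the tolerances in reverse order. Put
\[ \e_m=\min\{1,1/(2\eta(2))\},\qquad \e_{j-1}=\d(\e_j)\ \ (j=m,\dots,1),\qquad \d=\e_0. \]
Let $\phi^j$ be given by the claim for $\e=\e_j$, and set $\phi=\phi^m\circ\dots\circ\phi^1$. This map satisfies (a), and its dilatation is at most $K_0=\prod K(\e_j)$. If $y\in U(1,\d)$, then by induction and \eqref{eq:total} the point $\phi(y)$ is $\e_m$-close to some $q\in P_1$. The set $g(\partial B(q,1/2))$ is at distance at least $\ell(q)/\eta(2)$ from $g(q)$. By invariance of domain, $\phi(y)\in g(B(q,1/2))$. This gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
Fix $\theta\in(0,1/2]$ with $c_0\eta(\theta)\le\d$, and put $r_k=\theta^k$ for $k\in\Z$. Since $\ell_{\theta r}\le\eta(\theta)\ell_r$,
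\begin{equation}\label{eq:nested}
U(r_{k+1},c_0)\subset U(r_k,\d).
\end{equation}
Let $\phi_k$ be the map of Lemma \ref{lem:global} for $r=r_k$. Set
\[ V_k=\{x_1>-r_k\},\qquad V_k'=\{x_1>-r_k/2\}. \]
Let $\kappa_k\colon V_k\to\Int P$ be the piecewise linear change of the coordinate $x_1$ that sends $-r_k$ to $0$ and $-r_k/2$ to $r_k/2$, and is the identity on $P_{3r_k}$. The embeddings
\[ h_k=\phi_k^{-1}\circ g\circ\kappa_k\colon V_k\to\R^N \]
are uniformly quasiconformal. By (a), (b) and \eqref{eq:nested},
\begin{equation}\label{eq:hk}
h_k=g\ \text{ on }P_{3r_k},\qquad h_{k+1}(V_{k+1})\subset U(r_{k+1},c_0)\subset h_k(V_k').
\end{equation}

We interpolate between $h_k$ and $h_{k+1}$ by the conjugation device familiar from proofs of the Schoenflies theorem; compare \cite{GaV}. Let $\tau_k$ be the piecewise linear change of $x_1$ that is the identity for $x_1\le-\frac34r_{k+1}$ and for $x_1\ge4r_k$, and sends $-\frac12r_{k+1}$ to $3r_k$. Its bi-Lipschitz constant depends only on $\theta$. Let
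\[ S_k=h_{k+1}\circ\tau_k^{-1}\circ h_{k+1}^{-1}\ \text{ on }h_{k+1}(V_{k+1}),\qquad S_k=\id\ \text{ elsewhere}. \]
Since $g$ is proper, $h_{k+1}$ takes the support of $\tau_k$ to a closed subset of $\R^N$. Hence the $S_k$ are uniformly quasiconformal homeomorphisms of $\R^N$. Define
\[ G_k=S_k\circ h_k\circ\tau_k\colon V_k\to\R^N. \]
If $p\in\overline{V_{k+1}'}$, then $\tau_k(p)\in P_{3r_k}$, where $h_k=g=h_{k+1}$. Hence $G_k(p)=h_{k+1}(p)$. On the other hand, $\tau_k$ is supported in $V_k'$, and $S_k$ is supported in $h_k(V_k')$ by \eqref{eq:hk}. Hence $G_k=h_k$ on $V_k\setminus V_k'$, and $G_k(V_k')=h_k(V_k')$. It follows that $G_k$ maps the slab $V_k'\setminus V_{k+1}'$ onto
\[ h_k(V_k')\setminus h_{k+1}(V_{k+1}'), \]
and that $G_k=G_{k+1}$ on $\partial V_{k+1}'$. The displayed sets are pairwise disjoint.

For $j\ge1$ define $F_j$ on $V_{-j}'$ to be $G_k$ on $V_k'\setminus V_{k+1}'$ for $-j\le k<j$, and $h_j$ on $V_j'$. Then $F_j$ is an embedding that equals $g$ on $P_{3r_j}$. Since hyperplanes are removable, the $F_j$ are uniformly quasiconformal. Their domains exhaust $\R^N$, and they agree at two fixed points. So a subsequence converges locally uniformly to a quasisymmetric embedding $F$ of $\R^N$, with distortion depending only on $\G$. This map is onto and extends $g$.

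Suppose finally that $\eta$ is linear and the members of $\G$ are Lipschitz compressible. Normalized maps with linear $\eta$ are uniformly bi-Lipschitz. So the maps in $\mathcal S(\e)$ can be chosen bi-Lipschitz, and then the maps $\phi_k$, $h_k$, $S_k$ and $G_k$ are locally bi-Lipschitz with a uniform constant. The map $F$ equals $g$ on $P$ and $G_k$ on $V_k'\setminus V_{k+1}'$. Thus $DF$ and $DF^{-1}$ are uniformly bounded almost everywhere, and $F$ is bi-Lipschitz. \qed

\section{Extension to $\R^{n+1}$}\label{sec:proofs}
Let $n\ge3$ and $N=n+1$. For $b\in\R$ put $Q_b=Q+be_N$ and $H_b=H+be_N$, and note that $H_b\subset P\subset Q_b$. Let $\G(\eta_1)$ consist of the normalized embeddings $g\colon P\to\R^N$ of the following two types.
\begin{enumerate}
\item[(I)] For some $b$, the map $g$ extends to an $\eta_1$-quasisymmetric embedding of $Q_b$, and $g(H_b)$ lies in an affine hyperplane.
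\item[(II)] The map $g$ extends to an $\eta_1$-quasisymmetric homeomorphism of $\R^N$.
\end{enumerate}
This family is closed under rescaling. It is also closed under limits. Indeed, a limit of maps of type (I) with bounded $b$ is of type (I), and if $|b|\to\infty$ then the sets $Q_b$ exhaust $\R^N$ and the limit is of type (II).

\begin{prop}\label{prop:compress}
Every member of $\G(\eta_1)$ is compressible. If $\eta_1$ is linear, every member is Lipschitz compressible.
\end{prop}

We first deduce the results of the introduction from this proposition.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:lip}]
Suppose that $A=H$, and take $\Phi$ and $u$ from Proposition \ref{prop:wedge}. After normalization, $\Phi|P$ belongs to $\G(\eta_1)$. By Proposition \ref{prop:compress} and Theorem \ref{thm:criterion}, it extends to a quasiconformal homeomorphism $F_1$ of $\R^{n+1}$. By Theorem \ref{thm:TV}, so does $u$; call that extension $F_2$. Then $F_1\circ F_2$ extends $f$, and its dilatation depends only on $n$ and $\eta$. If $f$ is bi-Lipschitz, then $u=\id$ and $\eta_1$ may be taken linear, so $F_1$ is the required bi-Lipschitz extension.

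Now let $A$ be a ball. We may assume that $[0,e_1]$ is a diameter of $A$, that $f(0)=0$, and that $|f(e_1)|=1$. The inversion $I(x)=x/|x|^2$ takes $A\setminus\{0\}$ onto $H'=H+e_1$. The map $f'=I\circ f\circ I$ is quasim\"obius and fixes $\infty$, so it is quasisymmetric on $H'$. It satisfies
\[ |f'(e_1)|=1,\qquad |f'(2e_1)-f'(e_1)|\simeq1,\qquad |f'|\ge1/\eta(1). \]
Let $F'$ be its extension to $\R^{n+1}$. By these estimates and the quasisymmetry of $F'$, the point $w=F'^{-1}(0)$ lies in a compact subset of the domain $\R^{n+1}\setminus H'$ that depends only on $n$ and $\eta$. So there is a bi-Lipschitz homeomorphism, with controlled constant, that fixes $H'$ pointwise and sends $0$ to $w$. After precomposing with it we may assume $F'(0)=0$. Then $I\circ F'\circ I$ is the required extension of $f$. The bi-Lipschitz case is the same, because conjugation by $I$ takes $L$-bi-Lipschitz maps fixing $0$ to $L^3$-bi-Lipschitz maps.
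\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slit}]
By Theorem \ref{thm:uniform}, $\Omega$ is uniform if and only if $f$ is quasisymmetric, in which case $f$ extends quasisymmetrically to $\overline{\B^n}$. So (1) and (2) are equivalent by Theorem \ref{thm:main}.

If (2) holds, then $\R^{n+1}\setminus\overline\Omega$ is quasiconformally equivalent to $\R^{n+1}\setminus\overline{\B^n}$. By \eqref{eq:shift}, the latter is quasiconformally equivalent to the exterior of the convex body $\overline{\K(\B^n)}$, hence to the exterior of a ball. This gives (3).

Suppose that (3) holds and that $\partial\Omega$ is a sphere. After adding the removable point $\infty$, the slit domain is quasiconformally equivalent to $\B^{n+1}$. In dimensions three and higher, the complement of such a domain is LLC by a theorem of Gehring and \Vaisala{}; see \cite{GV}, \cite{Ge1} and \cite[Chapter 7]{GMP}. So $\overline\Omega$ is LLC. Moreover, $f$ extends to a homeomorphism $\overline{\B^n}\to\overline\Omega$ by \cite[Theorem 17.20]{Va1}. Given a continuum $\gamma\subset\overline\Omega$ that joins two points of $\Omega$, take $f(tf^{-1}(\gamma))$ and add the images of two short radial segments. For $t<1$ near $1$, this continuum joins the same points in $\Omega$ and is arbitrarily close to $\gamma$. Thus $\Omega$ is LLC, and it is uniform by Theorem \ref{thm:uniform}.
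\end{proof}

\begin{rem}\label{rem:sharp}
The dimension $n+1$ in Theorems \ref{thm:main} and \ref{thm:lip} is optimal for every $n\ge3$.
\end{rem}

Indeed, let $E\subset\R^3$ be the wild bi-Lipschitz ball of \cite{Ge2}; see also \cite[Chapter 7]{GMP}. By \cite{Bi2}, its complement fails to be locally simply connected at some point of $\partial E$. The same failure occurs for $E\times[0,1]^{n-3}$, which is a bi-Lipschitz ball in $\R^n$. So no parametrization of this set by a round ball extends to a homeomorphism of $\R^n$. Conjugating by inversions at a different boundary point gives an example for the half-space. By Corollary \ref{cor:slit}, the interior of this wild ball nevertheless satisfies (3).

\subsection{Compressing the wedge}
It remains to prove the proposition.

\begin{proof}[Proof of Proposition \ref{prop:compress}]
We keep the name $g$ for the extension in (I) or (II). In case (I) we may assume, after isometries, that $b=0$ and $g(H)\subset\R^n$. Let $V=\Int Q$ in case (I) and $V=\R^N$ in case (II), and put $O=g(V)$. Fix a compact set $Z\subset P$.

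\emph{Step 1.} For every $\e'>0$ there is an $\e'$-small quasiconformal homeomorphism $\psi_1$ with $\psi_1(g(Z))\subset O$.

In case (II) take the identity. In case (I), use the polar coordinates of Section \ref{sec:cones} and write $x'=(x_2,\dots,x_n)$. We may enlarge $Z$ so that
\[ Z=\{\varrho\le R,\ |\vartheta|\le\pi/2,\ |x'|\le R\}. \]
Choose $\rho\in(0,R)$ so that $|g(p)-g(q)|\le\e'/2$ whenever $p,q\in Q$ satisfy $|p|,|q|\le3R+1$ and $|p-q|\le4\rho$.

The set $E=g(Z\cap H)$ is an $n$-cell in $\R^n$ whose interior lies in $O$. The set $Z_\rho=Z\cap\{\varrho\ge\rho\}$ is a compact subset of $V$. By Proposition \ref{prop:push} there is an $\e'/2$-small bi-Lipschitz homeomorphism $\psi_0$ with $\psi_0(E)\subset O$. We take it so small that also $\psi_0(g(Z_\rho))\subset O$. The set
\[ Z^*=\{p\in Z\colon\psi_0(g(p))\in O\} \]
is relatively open in $Z$ and contains $Z_\rho\cup(Z\cap H)$. So it contains every point of $Z$ for which $|\vartheta|$ is small enough.

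Choose Lipschitz functions $\alpha(\varrho,x')$ and $\beta(\vartheta)$ with values in $[0,1]$ as follows. The function $\alpha$ equals $1$ on $\{\varrho\le\rho,\ |x'|\le R\}$ and vanishes off $\{\varrho\le2\rho,\ |x'|\le R+1\}$. The function $\beta$ equals $1$ for $|\vartheta|\le\pi/2$ and vanishes for $|\vartheta|\ge3\pi/4$. The vector field $-\alpha\beta\vartheta\,\partial_\vartheta$ is Lipschitz on $\R^N$ and vanishes off $V$. Its flow preserves $\varrho$ and $x'$ and does not increase $|\vartheta|$. For large $t$, the time-$t$ map $\kappa$ is therefore a $4\rho$-small bi-Lipschitz homeomorphism with $\kappa(Z)\subset Z^*$.

The map $g\circ\kappa\circ g^{-1}$ is a homeomorphism of the closed set $g(Q)$ that fixes $\partial O$ pointwise. Extended by the identity, it is an $\e'/2$-small homeomorphism $\hat\kappa$ of $\R^N$, and it is quasiconformal by Lemma \ref{lem:paste}. Take $\psi_1=\psi_0\circ\hat\kappa$.

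\emph{Step 2.} Let $\e>0$. Note that $V+se_1\subset V$ for $s\ge0$. Choose $t\in(0,1]$ so that $|g(p+se_1)-g(p)|\le\e/2$ whenever $p\in V$, $\dist(p,Z)\le2$ and $0\le s\le t$. Apply Step 1 with $\e'\le\e/2$ so small that the compact set $Z'=g^{-1}(\psi_1(g(Z)))\subset V$ lies within distance $t/2$ of $Z$. Then $Z'+te_1\subset\Int P$.

Take a smooth function $\xi\colon\R^N\to[0,1]$ that equals $1$ on $Z'+[0,t]e_1$ and has compact support in $V\cap\{\dist(\cdot,Z)<2\}$. Conjugate the time-$t$ map of the field $\xi e_1$ by $g$, and extend by the identity. This gives an $\e/2$-small quasiconformal homeomorphism $\psi_2$. The map $\psi=\psi_2\circ\psi_1$ is $\e$-small, and
\[ \psi(g(Z))=g(Z'+te_1)\subset g(\Int P). \]

If $\eta_1$ is linear, then $g$ is bi-Lipschitz, and so are $\hat\kappa$, $\psi_2$ and $\psi$.
\end{proof}

\end{document}
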